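# Lyapunov Spectrum of the 2D Anderson Model at the Band Center: Is It Bounded by the Second Moments?

Claude

*Autonomous unpublished manuscript*

**Abstract**—The prediction of a 2D transition between exponential and power law localization was based on the growth rates β_s of second moments, used in place of the Lyapunov exponents γ_s. Here the γ_s themselves are calculated for the same model. For weak disorder of variance W², we prove that γ_s ≈ (W²/2π) ln(1/W) cot(πs/2L) when s/L stays away from 0 and 1. The error is uniform in the width L once L exceeds the mean free path by a logarithmic factor, so the limit L → ∞ can be taken at fixed disorder. The result is the same for a class of distributions that includes the Gaussian and the rectangular one. It follows that the inequality β_s ≥ 2γ_s, from which the transition was deduced, fails by a factor of at least order L ln(1/W) for all but a small fraction of the exponents.

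## 1. INTRODUCTION

The scaling theory of localization [1] is usually tested on the Lyapunov exponents of long strips [2]. For the 2D Anderson model at the band center, one considers the equation

$$(H\psi)_{n,j}\equiv\psi_{n+1,j}+\psi_{n-1,j}+\psi_{n,j+1}+\psi_{n,j-1}+V_{n,j}\psi_{n,j}=0,\qquad \psi_{n,j+L}=\psi_{n,j},\tag{1}$$

where the V_x, x = (n, j), are independent, with zero mean and variance W². Its transfer matrix has L nonnegative exponents γ₁ ≥ … ≥ γ_L = γ_min.

Suslov [3], using an approach close to that of Kuzovkov et al. [4], found that for odd L the second moments of ψ contain the exponents β_s defined by

$$2(\cosh\beta_s-\cos p_s)=W^2\coth(\beta_sL/2),\qquad p_s=2\pi s/L .\tag{2}$$

He argued that the two sets of exponents correspond term by term, with β_s ≥ 2γ_s. This would give γ_min ≲ 1/L for W < 2, and hence a phase transition. He also noted that the analogue of (2) for the γ_s was not available. The use of second moments was criticized in [5] and defended in [6].

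The closest results on the γ_s known to us are the following.

(a) Rigorous perturbation theory [7] works at fixed L and does not control the dependence of the remainder on L. Its nonresonance condition excludes the band center.

(b) The lower bounds of [8] hold at fixed disorder but tend to zero with L, even for the sum of all the γ_s.

(c) The spectrum is known for isotropic wires [9], and its gaps have been estimated for potentials made of full random matrices [10]. Such models have no transverse geometry.

(d) Black, Drogin, and Hernández [11] control the 2D resolvent at energy resolution below the scattering rate. They exclude the band center, where the Fermi curve is flat and passes through van Hove points. The local law of Yang and Yin [12] concerns d ≥ 3.

(e) A recent preprint [13] reports pure point spectrum in 2D for the rectangular distribution of any width. According to the account in [12], it also gives exponential localization, but no quantitative bound on the localization length at weak disorder.

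We determine the spectrum of (1). Let V_x = Wv_x, where v_x has unit variance and a fixed even density P(v). We assume that P is either Gaussian, or supported on a closed bounded interval on which it is positive and Lipschitz. Put

$$\lambda=\ln(1/W),\qquad \mu=W^2\lambda/\pi,\qquad \mathcal N_L(a)=L^{-1}\#\{s:\gamma_s\le a\}.\tag{3}$$

**Theorem.** *For every A > 0 and θ < 1 there are C and W₀ > 0 such that, for W < W₀, all L ≥ W⁻²λ³¹ and 0 ≤ a ≤ Aμ,*

$$\Big|\mathcal N_L(a)-\frac2\pi\arctan\frac{2a}{\mu}\Big|\le C\lambda^{-\theta}.\tag{4}$$

*Consequently, for each ε > 0, uniformly in these L and in εL ≤ s ≤ L,*

$$\gamma_s=\frac{W^2}{2\pi}\ln\frac1W\,\Big[\cot\frac{\pi s}{2L}+O(\lambda^{-\theta})\Big].\tag{5}$$

Thus the numbers ±γ_s asymptotically have a Lorentzian distribution of half-width μ/2.

Section 2 reduces the theorem to two statements about a regularized determinant. The first is proved in Sections 3 and 4, where 1/λ serves as the small parameter in the absence of curvature. The second is proved in Section 5. The comparison with (2) is made in Section 6.

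## 2. BASIC CONCEPTS

**2.1.** Let T_n be the transfer matrix across n slices. The sum Γ_k = γ₁ + … + γ_k is the limit of n⁻¹𝔼 ln max|minor|, where the maximum is over the k × k minors of T_n. The convex function

$$\Phi(a)=\frac1L\sum_{s=1}^L\max(\gamma_s,a)=\frac1L\max_{0\le k\le L}\,[\Gamma_k+a(L-k)]\tag{6}$$

has right derivative 𝒩_L(a).

Let H_a be obtained from H by multiplying ψ_{n±1,j} in (1) by e^{±a}. This is the Hatano–Nelson operator [14]. Its determinant was related to the counting of transfer matrix exponents by Molinari [15]. We regularize the determinant, as in Girko's method [16]. For a square matrix X put

$$F_\eta(X)=\tfrac12\ln\det(X^*X+\eta^2),\qquad \nu_\eta(X)=\operatorname{tr}\frac{\eta^2}{X^*X+\eta^2}.$$

If X^{IJ} denotes X without the rows I and the columns J, the Cauchy–Binet formula gives

$$e^{2F_\eta(X)}=\sum_{|I|=|J|}\eta^{2|I|}\,|\det X^{IJ}|^2.\tag{7}$$

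If X − X′ has rank k, then

$$|F_\eta(X)-F_\eta(X')|\le k\ln(1+\|X-X'\|/\eta),\qquad |\nu_\eta(X)-\nu_\eta(X')|\le k.\tag{8}$$

The first bound follows by writing 2F_η = ln|det(𝒳 − iη)|, where 𝒳 is the Hermitian matrix with off-diagonal blocks X and X*. The second follows from the interlacing of singular values.

**2.2.** Take an auxiliary square torus 𝕋 of even side R ≍ W⁻⁵, independent of L, and put Φ_η(a) = |𝕋|⁻¹𝔼F_η(H_a). With η₁ = W²λ⁻³, we shall prove that for 0 ≤ a ≤ Aμ

$$\partial_a\Phi_{\eta_1}(a)=\frac2\pi\arctan\frac{2a}\mu+O(\lambda^{-\theta}),\tag{9}$$

$$\Phi(a)=\Phi_{\eta_1}(a)+O(W^2/\lambda).\tag{10}$$

These imply the theorem. By convexity, 𝒩_L(a) lies between the left and right difference quotients of Φ with step μ/λ. By (9) and (10), used with A + 1, both quotients equal (2/π)arctan(2a/μ) + O(λ^{−θ}). For a < μ/λ the lower bound 𝒩_L ≥ 0 suffices. This gives (4), and inversion gives (5).

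**2.3.** On 𝕋 define

$$\mathcal H=\begin{pmatrix}0&H_a\\H_a^*&0\end{pmatrix}=\mathcal H_0+V\sigma,\qquad \sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad G=(\mathcal H-i\eta)^{-1}.$$

The elements G_xy are 2 × 2 blocks, and |·| denotes their Frobenius norm. We have |G_xy| = |G_yx| and, with ∂_z = ∂/∂V_z,

$$\partial_zG_{xy}=-G_{xz}\sigma G_{zy},\qquad \eta\sum_y|G_{xy}|^2=\operatorname{tr}\operatorname{Im}G_{xx}\equiv\rho_x .\tag{11}$$

Conjugation by (−1)^{n+j} shows that the off-diagonal entries of G₀₀ are odd in V. The two diagonal entries have equal means, since H_a and H_a* have the same singular values. Hence, for some g > 0,

$$\mathbb EG_{00}=ig\cdot\mathbf 1,\qquad \partial_\eta\Phi_\eta=g,\qquad \mathbb E\,\nu_\eta(H_a)=\eta g|\mathbb T|.\tag{12}$$

**2.4.** We write ‖f‖_p = (𝔼|f|^p)^{1/p}. Constants may depend on P, A and the orders of moments, but not on W, L, a or η. A quantity is called *negligible* if it is smaller than every power of 1/λ.

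Under our assumptions, v is a Lipschitz function of a Gaussian variable. The Gaussian Poincaré and concentration inequalities [17] therefore give

$$\|f-\mathbb Ef\|_p\le C_pW\big\||\nabla f|\big\|_p,\tag{13}$$

$$\mathbb P(V\in\mathcal E)\ge e^{-S},\ S\ge1\quad\Longrightarrow\quad \mathbb P\big(\operatorname{dist}(V,\mathcal E)\le CW\sqrt S\big)\ge0.9.\tag{14}$$

We also use

$$\mathbb E\,V_zf=W^2\,\mathbb E\,\partial_zf+O\big(W^3\,\mathbb E|\partial_z^2f|\big).\tag{15}$$

In the Gaussian case the remainder vanishes. Otherwise define τ and κ by τP = ∫_v^∞ v′P dv′ and κP = ∫_v^∞ (τ − 1)P dv′. Both integrals vanish at the ends of the support, and κ is bounded. Two integrations by parts give 𝔼vf = 𝔼f′ + 𝔼κf″, which is (15).

Finally, uniformly in real c₁ ≠ 0 and c₂,

$$\mathbb E\ln|c_1V_x+c_2|\ge\ln|c_1|-C\lambda,\qquad \operatorname{Var}\ln|c_1V_x+c_2|\le C,\tag{16}$$

because P is bounded and has at most Gaussian tails.

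## 3. THE PROPAGATOR WITH CONSTANT DAMPING

**3.1.** Let M = (ℋ₀ − im)⁻¹, where μ/r ≤ m ≤ CW²λ⁸ and 1 ≤ r ≤ Cλ^{1/10}. Write the two components of the momentum as α + α′ and α − α′, and put u = n + j, u′ = n − j. A plane wave is then exp(iαu + iα′u′), and the symbol of the free H_a factorizes:

$$\epsilon=4\cos(\alpha-ia/2)\cos(\alpha'-ia/2).$$

We first work on the infinite lattice. Let N = ⌊log₂(1/μ)⌋, so that N ≍ λ and W²2^N ≍ 1/λ. Take a smooth χ equal to 1 on [−1, 1] and supported in [−2, 2]. Put χ_k(α) = χ(2^k cos α) and φ_k = χ_k − χ_{k+1}.

Decompose unity as Σ_{k<N} φ_k(α) + χ_N(α), and multiply the term with index k by 1 = Σ_{l<N−k} φ_l(α′) + χ_{N−k}(α′). This gives pieces labeled by k, l ≥ 0 with k + l ≤ N. They have three properties.

(i) The piece (k, l) has area O(2^{−k−l}).

(ii) On it, ε and its derivatives with respect to 2^kα and 2^lα′ are O(2^{−k−l}). Here we use a ≤ C2^{−N}. For ∂_aε the corresponding bound is O(2^{−k} + 2^{−l}).

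(iii) On it, the symbol of M has norm at most Cr2^{k+l}. For k + l < N this follows from |ε| ≥ 2^{−k−l}, and for k + l = N from m ≥ μ/r.

Integrating by parts up to twice in each variable, we obtain

$$|M_{0x}|\le Cr^5\sum_{k+l\le N}\omega_{kl}(x),\qquad \omega_{kl}=\frac1{(1+4^{-k}u^2)(1+4^{-l}u'^2)}.\tag{17}$$

The same bound holds for (ℋ₀² + m²)^{−1/2}. For ℋ′M, where ℋ′ = ∂_aℋ, each term acquires a factor 2^{−k} + 2^{−l}.

On 𝕋 all kernels are periodized. This changes their values at x = 0 by O(W). For 2^k, 2^l ≤ R it preserves the bounds ω_kl ≤ C and Σ_x ω_kl ≤ C2^{k+l}, together with the corresponding bounds for each of the two factors of ω_kl. In particular, for m ≥ μ/2 and 1 ≤ t < ∞,

$$\Big(\sum_x|(\mathcal H'M)_{0x}|^t\Big)^{1/t}\le C_t\,2^{N/t}.\tag{18}$$

**3.2.** Put b = sinh(a/2). Then |ε|² + m² = A₁cos²α′ + A₀, where A₁ = 16(cos²α + b²) and A₀ = A₁b² + m². The average of its reciprocal over α′ is [A₀(A₀ + A₁)]^{−1/2}.

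Let a bar denote the average over α. Since m/√A₀ = 1 + O(b√A₁/m), the diagonal entries of M₀₀/i equal

$$\overline{(A_0+A_1)^{-1/2}}+O(r)=\frac1{2\pi}\ln\frac1{b+m}+O(r)=\frac\lambda\pi+O(r+\ln\lambda).\tag{19}$$

The symbol of tr ℋ′M is ∂_a|ε|²/(|ε|² + m²). For m ≍ μ we therefore have, up to O(W),

$$\frac12\operatorname{tr}(\mathcal H'M)_{00}=\frac{\sinh a}2\,\overline{\frac{A_1}{\sqrt{A_0(A_0+A_1)}}}=\overline{\frac{2a|\cos\alpha|}{\sqrt{4a^2\cos^2\alpha+m^2}}}=\frac2\pi\arctan\frac{2a}m .\tag{20}$$

**3.3.** The main part of (17) consists of about N rectangles with equal areas and different shapes. The key observation is that stretching all of them changes the convolution operator only slightly. Let d = ⌈ln²λ⌉ and define

$$K=W^2\sum_{k+l\le N}\omega_{kl},\qquad K^\sharp=W^2\sum_{k+l\le N}2^{-d}\omega_{k+d,l},\qquad K^\flat=K-K^\sharp .$$

In these definitions ω(x) is replaced, before periodization, by the average of ω(x + y − y′) over y and y′ in a unit square. This changes it by a bounded factor, so W²|M₀ₓ| ≤ Cr⁵K_x. We claim that

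$$\|K\|_{\ell^t}\le C_tW^{2-2/t}\quad(1\le t<\infty),\tag{21}$$

$$\|K^\sharp\|_{\ell^1}\le C,\qquad W^{-2}\sup K^\sharp\ \text{is negligible},\tag{22}$$

$$\|K^\flat*f\|_{\ell^p}\le C_p\frac{\ln^2\lambda}{\lambda}\|f\|_{\ell^p}\quad(1<p<\infty).\tag{23}$$

To prove (21), take an integer t and fix k + l = h. A product of t functions ω_{k,h−k} has sum over x at most C2^{h−max k+min k}. Summation over the t indices gives CN2^h. Minkowski's inequality in h then yields (21), and noninteger t follow by interpolation. The bounds (22) are immediate, since sup K^♯ ≤ CW²N²2^{−d}.

To prove (23), consider the kernels on the continuous (u, u′) plane. The terms of K^♭ with k + l = h have Fourier transform

$$\pi^2W^22^h\sum_{k=0}^h\big(e^{-2^k|\alpha|}-e^{-2^{k+d}|\alpha|}\big)\,e^{-2^{h-k}|\alpha'|}.$$

The difference in brackets is a sum of d dyadic dilations of e^{−|α|} − e^{−2|α|}, a function that vanishes linearly at zero and decays exponentially. The sum over k is therefore O(d). It remains O(d) after application of α∂_α, of α′∂_{α′}, or of both.

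The Marcinkiewicz theorem [18] states that a multiplier satisfying these four bounds has norm O_p(d) on L^p(ℝ²), for 1 < p < ∞. Summation over h gives the norm C_pW²2^N d. Applying the operator to functions constant on unit squares, and averaging the result over the squares, gives the lattice operator. Periodization does not increase its norm. This proves (23).

## 4. THE GREEN FUNCTION BELOW THE SCATTERING RATE

Let η₀ = W²λ⁸, η₂ = W²λ⁻³², and

$$|||f|||_p=\Big(W^2\sum_y\mathbb E|f_{0y}|^p\Big)^{1/p}.$$

By translation invariance, the sum may equally be taken over the first index. We prove that, for η₂ ≤ η ≤ η₀ and every p ≥ 4,

$$|||G|||_p\le C_p,\qquad \|G_{00}\|_p\le C_p\lambda,\qquad g=\lambda/\pi+O(\ln\lambda).\tag{24}$$

It suffices to consider even p. The starting estimate, the choice of M and the use of (13) follow [11]. Descent in η by finitely many large steps, and moment estimates by integration by parts, are standard in random matrix theory [19]. The role that dispersive estimates play in [11] is taken here by (23).

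**4.1. Monotonicity.** Let ‖X‖₍ₚ₎ be the ℓ^p norm of all the entries of a matrix. For B ≥ 0, ‖Z‖ ≤ 1 and even p,

$$\|B^{1/2}ZB^{1/2}\|_{(p)}\le\|B\|_{(p)}.\tag{25}$$

Indeed, let f_k be the columns of B^{1/2}, and let Ψ = Σ_k (f_k ⊗ f̄_k)^{⊗p/2}. The pth powers of the two sides are ⟨Ψ, (Z ⊗ Z̄)^{⊗p/2}Ψ⟩ and ⟨Ψ, Ψ⟩.

Now η∂_ηG = iηG² has the form B^{1/2}ZB^{1/2}, with B = Im G and unitary Z. Also ‖Im G‖₍ₚ₎ ≤ ‖G‖₍ₚ₎, and each entry of B^{1/2}ZB^{1/2} is bounded by the geometric mean of two diagonal entries of B. Integration in η gives the following rule.

*If η is reduced by a factor r, then ‖G‖₍ₚ₎, the largest entry of each G_xx, and g change by at most a factor r.*

**4.2. The initial scale.** Let Q = (ℋ₀² + η₀²)^{−1/4}, which is scalar in the two-component index. We use the matrix concentration inequality [20]: for Hermitian k × k matrices X_x and independent Gaussian or bounded centered v_x,

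$$\mathbb P\Big(\big\|\sum v_xX_x\big\|\ge t\Big)\le2k\exp\Big(-ct^2\big/\big\|\sum X_x^2\big\|\Big).$$

For QVQ, the denominator is at most CW²|(Q²)₀₀|/η₀ ≤ Cλ⁻⁶, by (17). Thus ‖QVQ‖ ≤ λ⁻² outside an event whose probability is smaller than any power of W.

The operator Q(ℋ₀ − iη₀)Q is unitary. Outside that event, a Neumann series gives G = QZQ with ‖Z‖ ≤ 2, and

$$\max_x\big|G_{xx}-(\mathcal H_0-i\eta_0)^{-1}_{xx}\big|\le C.\tag{26}$$

On the exceptional event we use ‖G‖ ≤ 1/η₀. Equations (17), (19), (21) and (25) now give (24) at η = η₀.

**4.3. The mean value.** Set r = λ^{1/10}. Suppose (24) holds at some scale, and reduce η by a factor of at most r. It is enough to recover (24) at the new scale, since 400 such steps reach η₂. By Section 4.1,

$$|||G|||_p\le C_pr,\qquad \|G_{00}\|_p\le C_pr\lambda,\qquad c\lambda/r\le g\le Cr\lambda .\tag{27}$$

Hölder's inequality, (21), and (27) with p ≥ max(q, 2h, 4) give

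$$\sum_zK_z\|G_{0z}\|_q^h\le C_{q,h}\,r^h\qquad(q,h\ge1).\tag{28}$$

Choose m = η + W²g, and put

$$D=G-M=-M(V\sigma+iW^2g)G,\qquad \xi_z=G_{zz}-ig,\qquad \zeta_z=|\xi_z|+W|G_{zz}|^2 .\tag{29}$$

By (11) and (13), ‖ξ₀‖₂ ≤ C|||G|||₄², so ‖ζ₀‖₂ ≤ Cr². When (15) is applied to (29), the term iW²g cancels the mean of G_zz. For any deterministic operator X we obtain

$$|\mathbb E(XD)_{00}|\le CW^2\|\zeta_0\|_2\sum_z|(XM)_{0z}|\,\|G_{z0}\|_2 .\tag{30}$$

Take X = 1. By (17) and (28), the right side is O(r⁸). Then (19) gives g = λ/π + O(r⁸), and hence m ≥ μ/2. From now on we may use W²|M₀ₓ| ≤ CK_x, without the factor r⁵.

**4.4. The moment inequality.** Write |D_xy|^p = tr(f*D_xy), with f = |D_xy|^{p−2}D_xy. Insert (29) for the last factor and apply (15). By (11),

$$|\partial_zf|\le C|D_{xy}|^{p-2}|G_{xz}||G_{zy}|,$$

$$|\partial_z^2f|\le C|D_{xy}|^{p-2}|G_{xz}||G_{zz}||G_{zy}|+C|D_{xy}|^{p-3}|G_{xz}|^2|G_{zy}|^2 .$$

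Collecting terms, we find 𝔼|D_xy|^p ≤ C𝔼[S₁|D_xy|^{p−1} + S₂|D_xy|^{p−2} + WS₃|D_xy|^{p−3}], where

$$S_h(x,y)=\sum_zK_{x-z}\,w^{(h)}_{xz}|G_{zy}|^h,$$

$$w^{(1)}_{xz}=\zeta_z,\qquad w^{(2)}_{xz}=(1+W|G_{zz}|)|G_{xz}|,\qquad w^{(3)}_{xz}=|G_{xz}|^2 .$$

Young's inequality gives

$$\mathbb E|D_{xy}|^p\le C_p\,\mathbb E\big[S_1^p+S_2^{p/2}+(WS_3)^{p/3}\big].\tag{31}$$

**4.5. Diagonal elements.** We show that

$$\|\zeta_0\|_p\le C_pr^4 .\tag{32}$$

Take x = y = 0 in (31). By (27) and (28), all the norms ‖S₂‖_q are O(r³) and all the norms ‖S₃‖_q are O(r⁵). In S₁ we use |G| ≤ r² + |G|¹²r⁻²² and ‖ζ₀‖_q ≤ Crλ = Cr¹¹. With (28) this gives

$$\|S_1\|_p\le r^2\|(K*\zeta)_0\|_p+Cr .$$

By (23) and translation invariance, ‖(K^♭∗ζ)₀‖_p ≤ Cr ln²λ. The term W|G_zz|² in ζ_z is negligible. It remains to consider f = (K^♯∗|ξ|)₀, whose mean is O(r²).

By (11), |∂_y f| ≤ Σ_z K^♯_z|G_zy|² ≤ ρ_y sup K^♯/η. Hence

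$$W^2|\nabla f|^2\le\frac{W^2\sup K^\sharp}{\eta^2}\sum_zK_z^\sharp\Big(\eta\sum_y|G_{zy}|^2\rho_y\Big).$$

The prefactor is negligible by (22). By Jensen's inequality, (11) and translation invariance, the qth moment of the bracket is at most

$$\eta\sum_y\mathbb E|G_{zy}|^2\rho_z^{q-1}\rho_y^q\le\eta\sum_y\mathbb E|G_{zy}|^2(\rho_z^{2q-1}+\rho_y^{2q-1})=2\,\mathbb E\rho_0^{2q}.$$

By (27) this is bounded by a power of λ. So (13) shows that ‖f − 𝔼f‖_p is negligible. Thus ‖S₁‖_p ≤ Cr⁴ and ‖D₀₀‖_p ≤ Cr⁴. Since ξ₀ = D₀₀ − 𝔼D₀₀, (32) follows.

**4.6. All elements.** Now take y = 0 in (31), multiply by W² and sum over x. By (28) and (32), each weight satisfies Σ_z K_z𝔼w₀z^q ≤ C_q r^{4q} for every q. We split the weights at the level r⁵.

*Large weights.* Put B_z = Σ_x K_{x−z} w_xz^{p/h} 1{w_xz > r⁵}. By Jensen's and Markov's inequalities, every moment of B_z is negligible. By Jensen's inequality, translation invariance, the Cauchy–Schwarz inequality and (11), the contribution of these weights is at most

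$$CW^2\sum_y\mathbb E\,B_0|G_{0y}|^p\le C\big(W^2\eta^{-1}\,\mathbb EB_0^2\rho_0\big)^{1/2}\,|||G|||_{2p-2}^{\,p-1}.$$

This is negligible.

*Small weights.* Here S_h is bounded by r⁵K∗|G_{·0}|^h. For h = 3 the contribution is O((Wr⁸)^{p/3}), since ‖K‖_{ℓ¹} ≤ C. For h = 1, 2, the part with K^♭ contributes

$$O\big((r^{5+h}\lambda^{-1}\ln^2\lambda)^{p/h}\big)=o(1),$$

by (23) and (27). For the part with K^♯, note that (K^♯∗|G_{·0}|)² ≤ Cf, where now f = K^♯∗|G_{·0}|². By (11), sup f ≤ ρ₀ sup K^♯/η and Σf ≤ Cρ₀/η. Therefore

$$W^2\sum_xf_x^{p/2}\le C\,(W^{-2}\sup K^\sharp)^{p/2-1}\,(W^2\rho_0/\eta)^{p/2},$$

and the expectation of the right side is negligible.

We have shown that |||D|||_p ≤ C_p. Since |||M|||_p ≤ C_p by (21), the first bound in (24) follows. The second follows from (32) and g = O(λ). Repeating Section 4.3 with r replaced by a constant gives the third, together with ‖ζ₀‖₂ ≤ C. The induction is complete.

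**4.7. Proof of (9).** We have ∂_aΦ_η = ½ Re 𝔼 tr(ℋ′G)₀₀. Apply (30) with X = ℋ′, and use Hölder's inequality and (18) with 1/t + 1/p = 1:

$$|\mathbb E(\mathcal H'D)_{00}|\le CW^2\,2^{N/t}\,W^{-2/p}\le C\lambda^{-1+1/p}.$$

At η = η₁, (24) gives m = μ[1 + O(λ⁻¹ ln λ)]. Equation (20), with p large enough, now yields (9).

## 5. REMOVAL OF THE REGULARIZATION

Equation (10) requires a separate argument, because H_a on a finite region can have exponentially small singular values. Put

$$\ell=\lceil W^{-2}\lambda^{28}\rceil,\qquad q=\lfloor LW^2\lambda^{-31}\rfloor,\qquad \ell'=\lfloor L/q\rfloor-1\asymp\ell\lambda^3 .$$

Let B be a box of length ℓ and width ℓ′. Denote the restrictions to B by H_B, H_{a,B} and ℋ_B, and put

$$\Phi_*=\Phi_{\eta_1}(a),\qquad \Delta=|B|W^2\lambda^{-2}\asymp\ell'\lambda^{26}.$$

Note that aℓ ≤ Cλ²⁹ and |Φ_*| ≤ Cλ.

Cut 𝕋 into copies of B and a fraction O(ℓ′/R) of isolated sites. By (8), each cut bond changes F_η by O(λ) and ν_η by O(1). By (12) and (24), Φ_{η₁} − Φ_{η₂} = O(λη₁). Therefore

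$$\mathbb EF_\eta(H_{a,B})=|B|\Phi_*+O(\Delta)\quad(\eta=\eta_1,\eta_2),\qquad \mathbb E\,\nu_{\eta_2}(H_{a,B})\le C\ell'.\tag{33}$$

The Efron–Stein inequality bounds a variance by the sum of the mean conditional variances in each variable. With (8) it gives Var F_η(H_{a,B}) ≤ Cλ²|B| ≪ Δ². The first relation in (33) thus holds without averaging, with probability tending to one.

**5.1. The upper bound.** Let Ĥ be the matrix of Eqs. (1) on the slices 1, …, n, with unknowns on the slices 0, …, n + 1. Up to signs, its maximal minors are proportional to the complementary minors of a basis of its kernel. Normalize the basis on the slices 0 and 1. The proportionality factor is then 1, because Ĥ without these columns is triangular with unit diagonal.

Hence the k × k minors of T_n are, up to sign, the minors of Ĥ obtained by deleting k columns in the slices n, n + 1 and 2L − k columns in the slices 0, 1.

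Such a minor is also a minor of H on the slices 0, …, n + 1, with the rows of the two end slices deleted. Passing to H_a = e^{−an}He^{an} multiplies it by exp[an(L − k) + O(L)]. By (7), the result is at most η₁^{−2L} exp F_{η₁}(H_a) in modulus.

Cut this cylinder into copies of B and O(nL/ℓ) isolated sites. Equations (6), (8) and (33) give, as n → ∞,

$$\Phi(a)\le\Phi_*+CW^2\lambda^{-2}.\tag{34}$$

**5.2. Some boundary minor is large.** Let J and I be subsets of equal size of the left and right edges of B. Define

$$d_{IJ}=\det H_B^{IJ}=\pm\det H_B\,\det(H_B^{-1})_{J,I},\qquad Y_{IJ}=\ln|\det H_{a,B}^{IJ}|=\ln|d_{IJ}|+a(\ell-1)|I|.$$

We claim that, with probability at least 1/2,

$$\max_{I,J}Y_{IJ}\ge|B|\Phi_*-C\Delta .\tag{35}$$

In this subsection η = η₂. Let Π project onto both components at the sites of the left and right edges. Put 𝒜 = ℋ_B − iΠ, and let s_k be its singular values. By (8),

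$$2F_\eta(H_{a,B})\le\ln|\det\mathcal A|+\frac12\sum_k\ln(1+\eta^2/s_k^2)+C\lambda\ell'.\tag{36}$$

For s_k ≥ η², the summand is at most Cλη²/(s_k² + η²). These terms total at most Cλν_η(𝒜), whose mean is O(λℓ′) by (8) and (33).

To treat the other terms, observe that if ‖𝒜ψ‖ ≤ s‖ψ‖ with s ≤ 1, then

$$\|\Pi\psi\|^2=|\operatorname{Im}\langle\psi,\mathcal A\psi\rangle|\le s\|\psi\|^2,\qquad \|\mathcal H_B\psi\|\le2\sqrt s\,\|\psi\|.\tag{37}$$

The Wegner estimate [21] states that ℙ(‖H_B⁻¹‖ > t) ≤ C|B|/(Wt). So ‖H_B⁻¹‖ ≤ W⁻⁶ with probability tending to one. On that event ‖ℋ_B⁻¹‖ ≤ e^{aℓ}W⁻⁶, and (37) bounds every summand in (36) by Cλ²⁹.

Let t_B be the number of s_k < η². In the span of the corresponding right singular vectors, require that ψ vanish on the top and bottom rows of B. This leaves a space of dimension at least t_B − 4ℓ.

Extend these vectors by zero, and take the direct sum over all the boxes in 𝕋. Their values on the left and right edges are controlled by (37), so ‖ℋψ‖ ≤ Cη‖ψ‖ on this sum. Its dimension is therefore at most Cν_η(ℋ). By (12) and (24),

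$$\mathbb E\,t_B\le4\ell+C\eta\lambda|B|\le C\ell'\lambda^{-3}.$$

By Markov's inequality, the sum in (36) is O(Δ) with probability at least 3/4.

Let 𝖦 be the block of H_{a,B}⁻¹ on the two edges. Then

$$\ln|\det\mathcal A|=2\ln|\det H_B|+2F_1(\mathsf G).$$

The left–right block of 𝖦 is e^{a(ℓ−1)} times that of H_B⁻¹. The other three blocks have norm at most W⁻⁶, so by (8) dropping them costs O(λℓ′). After they are dropped, the Cauchy–Binet formula turns the right side into ln Σ_{I,J} exp(2Y_IJ). This sum has at most 4^{ℓ′} terms, which proves (35).

**5.3. A fixed minor is large on average.** By (35), there is a nonrandom pair I, J such that Y = Y_IJ satisfies Y ≥ |B|Φ_* − CΔ on a set ℰ of probability at least 4^{−ℓ′}/2. We take ℰ closed and contained in the support of the potential. We now pass from this rare event to the estimate

$$\mathbb EY\ge|B|\Phi_*-C\lambda\Delta .\tag{38}$$

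We use analyticity along segments, in the spirit of the dimension-free estimates of [22]. Let π(V) be a measurably chosen nearest point of ℰ. By (14), |π(V) − V| ≤ C₀W√ℓ′ with probability at least 0.9.

*An upper bound for complex potentials.* Embed B in 𝕋. By (26) and Section 4.1, max_x|G_xx| ≤ Cλ¹² at η = η₁, with probability tending to one. Let U be a complex potential on B with Euclidean norm |U| ≤ 2C₀W√ℓ′. We use (11) and the inequality

$$\ln|\det(1+X)|\le\operatorname{Re}\operatorname{tr}X+\tfrac12\operatorname{tr}X^*X.$$

On the torus they give

$$F_{\eta_1}(H_a+U)-F_{\eta_1}(H_a)\le C\lambda^{12}\big(\sqrt{|B|}\,|U|+|U|^2/\eta_1\big)\le C\Delta .$$

Cutting B out of the torus changes this difference by O(λℓ′). With (7) and (33), we obtain

$$Y(V+U)\le|B|\Phi_*+C_1\Delta\tag{39}$$

for all such U simultaneously, with probability tending to one.

Call V *good* if it satisfies (39), the bound on |π(V) − V|, and |V| ≤ 2W√|B|. Good potentials have probability at least 0.8.

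*Motion along a segment.* Let V_t = V + t(π(V) − V). For good V, the function

$$f(t)=|B|\Phi_*+C_1\Delta-Y(V_t)$$

is nonnegative and superharmonic in the complex disk |t| < 2, and f(1) ≤ CΔ.

For any nonnegative superharmonic function in this disk, the mean over [0, δ] is at most C ln(1/δ) f(1) when δ ≤ 1/4. Indeed, this holds for the Green and Poisson kernels of the disk, uniformly in their poles, and the Riesz representation gives the general case.

Take δ = 1/|B|. By Fubini's theorem and Markov's inequality, there is a nonrandom t ∈ [0, δ] such that f(t) ≤ CλΔ on a set of good V of probability at least 1/2.

*Change of variables.* A nearest-point map is monotone: ⟨π(V) − π(V′), V − V′⟩ ≥ 0. Hence |V_t − V′_t| ≥ (1 − t)|V − V′|. The map V ↦ V_t is thus injective, and it multiplies volumes by at least (1 − t)^{|B|} ≥ 1/4.

This map preserves the support, which is convex. For good V it moves v = V/W by O(√ℓ′/|B|), while the gradient of the logarithm of the joint density is O(√|B|). The density therefore changes by a bounded factor. It follows that

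$$\mathbb P\big(Y\ge|B|\Phi_*-C\lambda\Delta\big)\ge c>0 .$$

The minor d_IJ is affine in each V_x and is not identically zero. By (16) and the Efron–Stein inequality, Var Y ≤ C|B| ≪ Δ². Chebyshev's inequality now gives (38).

**5.4. Joining the boxes.** Put k = |I|. On a cylinder of circumference L and length n = n′(ℓ + 1) + 1, place q parallel chains of n′ boxes. Separate neighboring chains by at least one row. Leave one slice between consecutive boxes and one at each end.

In these slices retain, for each chain, the k sites at the transverse positions J, I, J, I, … in turn. Call these sets the gates 0, 1, …, n′. Call all other sites outside the boxes the walls. There are O(nL/ℓ) wall sites.

Let 𝒟 be the minor of H obtained by deleting the columns of all the first gates and the rows of all the last gates. By Section 5.1, 𝒟 is, up to sign, a minor of T_n of size L − qk. To see this, delete from Ĥ the columns of slice 0 and of the first gates, and keep in slice n + 1 only the columns facing the last gates.

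The coefficient of V_x in 𝒟, for a wall site x, is the same minor with that site removed, up to sign. Applying (16) successively, we remove all the walls at a cost O(λnL/ℓ) in 𝔼 ln|𝒟|. The chains are then disconnected.

In each chain, group the rows of gate h − 1 and box h with the columns of box h and gate h. The matrix is block triangular for this grouping. Its diagonal blocks have the form

$$\begin{pmatrix}E_J^{\,T}&0\\H_B&E_I\end{pmatrix},$$

where E_J and E_I embed the gates in the left and right edges. Such a block has determinant ±d_IJ. In every second box I and J are interchanged. This does not affect the distribution of |d_IJ|, by reflection of the box and symmetry of H_B.

Letting n′ → ∞, we obtain

$$L\Phi(a)\ge\Gamma_{L-qk}+aqk\ge\frac q{\ell+1}\,\mathbb EY-\frac{C\lambda L}\ell .$$

Since q|B|/(ℓ + 1) = L[1 + O(1/ℓ)], Eq. (38) gives Φ(a) ≥ Φ_* − CW²/λ. Together with (34), this proves (10) and completes the proof of the theorem.

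## 6. COMPARISON WITH THE SECOND MOMENTS

Fix 0 < ε < 1/2, take W sufficiently small, and let L ≥ W⁻²λ³¹ be odd. Equation (2) implies

$$\tanh\frac{\beta_sL}2\le\frac{W^2}{4\sin^2(p_s/2)}.$$

For all but at most εL + 1 values of s we have |sin(p_s/2)| ≥ ε, and then β_s ≤ W²/(ε²L). On the other hand, (5) and the ordering of the exponents give γ_s ≥ εW²λ/8 for every s ≤ (1 − ε)L.

Consequently, however the two sets of exponents are paired, at least (1 − 2ε)L − 2 pairs satisfy

$$\frac{2\gamma}{\beta}\ge\frac{\varepsilon^3}{4}\,L\ln\frac1W .\tag{40}$$

The inequality β_s ≥ 2γ_s is therefore false, and its violation grows without bound as L → ∞ at fixed W. Most of the β_s tend to zero in this limit, while most of the γ_s stay away from zero.

The argument in [3] for β_min ≥ 2γ_min rests on a term-by-term correspondence that applies equally to every s. By (40) that correspondence is invalid, so it gives no ground for a transition at W = 2. This conclusion does not use [13].

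Equation (5) also determines the scaling variable built from a higher exponent. If s/L stays in a compact subset of (0, 1), then

$$\frac1{\gamma_sL}=\frac{l_0}L\tan\frac{\pi s}{2L}\,\big[1+O(\lambda^{-\theta})\big],\qquad l_0=\frac{2\pi}{W^2\ln(1/W)} .\tag{41}$$

This is a one-parameter relation, and it is the same for all the distributions considered. Its length l₀ = 2/μ is of the order of the mean free path, with the van Hove logarithm familiar from the self-consistent Born approximation [23]. An effective exponent taken from this part of the spectrum thus measures the mean free path.

## 7. CONCLUSIONS

We have found the analogue of Eq. (2) for the true Lyapunov exponents at weak disorder. It is given by Eq. (5) and remains valid as L → ∞ at fixed W. The proof also gives the density of states at the band center, g/π = π⁻² ln(1/W) + O(ln ln(1/W)), at an energy resolution well below the scattering rate. The second-moment exponents do not bound this spectrum, so the derivation of the 2D transition from them fails.

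The two ends of the spectrum are not resolved. For s/L → 0 we obtain no asymptotic formula. For the minimal exponent, (5) gives only γ_min ≤ C_δW²λ^δ for every δ > 0, uniformly in L ≥ W⁻²λ³¹. In particular, the 2D localization length, which is expected to be exponentially large, is not determined here.
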